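\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\mc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\ms}{\mathsf}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rd}{\mathrm d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{\bf Global exact controllability of the free-boundary\\ Navier--Stokes problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
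We study the controllability of a drop of viscous incompressible liquid in two or three dimensions. The velocity obeys the Navier--Stokes equations, and the boundary is free of stress and moves with the liquid. Surface tension and gravity are neglected. The control is a force confined to a fixed, arbitrarily small open set. We prove that, in any given time, a smooth initial state of any size can be brought exactly to rest, with exactly any prescribed smooth shape that meets this set, is isotopic to the initial shape and has the same volume. We first write the problem in a cylindrical domain, around a motion that carries the whole surface through the control region. An observability inequality for the Stokes system with stress-free boundary then gives the exact controllability of the linearized problem, displacement of the surface included. Finally, the distributed force that sustains the reference motion is moved into the control region by means of rapidly oscillating potential flows.
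\end{abstract}

\noindent{\bf Keywords:} Free-boundary problems, Navier--Stokes equations, global exact controllability, Carleman inequalities, return method.

\smallskip\noindent{\bf Mathematics Subject Classification:} 35R35, 35Q30, 76D55, 93B05, 93C20

\tableofcontents

\section{Introduction}

Liquid masses bounded by a free surface appear in drop printing, glass forming and casting. In such processes one would like to dictate the final form of the liquid while acting on a small part of it. The region filled by the liquid is then an unknown, and the control must steer it together with the fields defined in it. B\'arcena-Petisco, Fern\'andez-Cara and Souza \cite{BFS} achieved this, locally, for the one-dimensional Stefan problem, where the region is described by a single number. They also draw attention to the corresponding question for the free-boundary Burgers equation \cite{GZ}, a one-dimensional model of viscous flow. Here we take up the flow problem itself, in two and three dimensions and for data of any size.

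Let $n\in\{2,3\}$ and fix $p\in[8,\infty)$. A {\it drop} is a bounded connected open subset of $\R^n$ with connected $C^\infty$ boundary. Two drops $\Omega_0,\Omega_1$ are {\it isotopic} if there is a smooth family of embeddings $Y_s:\ol{\Omega_0}\to\R^n$ with $Y_0=\id$ and $Y_1(\Omega_0)=\Omega_1$. We write $\nabla u=(\partial_ju_i)_{ij}$ and
\[
\ms D(u):=\tfrac12(\nabla u+\nabla u^T),\qquad \ms T(u,\pi):=2\ms D(u)-\pi I,\qquad \mc N(u):=u_t+(u\cdot\nabla)u-\Delta u .
\]
The system under study is
\begin{equation}\label{NS}
\left\{\begin{array}{lcl}
\mc N(u)+\nabla\pi=f1_\omega,\quad \dv u=0&\text{in}&\Omega(t),\ \ t\in(0,T),\\[2pt]
\ms T(u,\pi)\nu=0,\quad V_\nu=u\cdot\nu&\text{on}&\partial\Omega(t),\ \ t\in(0,T),\\[2pt]
\Omega(0)=\Omega_0,\quad u(\cdot,0)=u_0 .&&
\end{array}\right.
\end{equation}
Here $\nu$ is the outer unit normal, $V_\nu$ is the normal velocity of $\partial\Omega(t)$ and $\omega\subset\R^n$ is a fixed open set. The force $f$ is the {\it control} and $(u,\Omega(\cdot))$ is the {\it state}. Without control, this is the problem of an isolated liquid mass studied in \cite{Sol,Shi}. Every drop at rest is an equilibrium.

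A solution is called {\it strong} if there are a drop $\Omega$ and a family of $C^1$ embeddings $X(\cdot,t):\ol\Omega\to\R^n$, with $X(\Omega,t)=\Omega(t)$, such that
\[
X\in W^{1,p}(0,T;W^{2,p}(\Omega)),\quad u\circ X\in W^{2,1}_p(\Omega\times(0,T)),\quad \pi\circ X\in L^p(0,T;W^{1,p}(\Omega))
\]
and $X_t=u\circ X$ on $\partial\Omega$. Compositions and inverses always refer to the space variable, and $W^{2,1}_p$ is the space of functions with two space derivatives and one time derivative in $L^p$.

\begin{theorem}\label{main}
Let $\Omega_0$ and $\Omega_1$ be isotopic drops of the same volume, and let $\omega$ be a connected open set that meets both. Let $u_0\in C^\infty(\ol{\Omega_0})^n$ be divergence-free, with $\ms D(u_0)\nu$ parallel to $\nu$ on $\partial\Omega_0$. Then, for every $T>0$, there exist a control $f\in L^p(\omega\times(0,T))^n$ and a strong solution to \eqref{NS} such that
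\[
\Omega(T)=\Omega_1\quad\text{and}\quad u(\cdot,T)=0\ \text{ in }\Omega_1 .
\]
\end{theorem}

\begin{remark}
Strong solutions preserve the volume and the isotopy class, so these two conditions are necessary. Nothing is assumed to be small. The set $\omega$ may be a tiny ball lying deep inside both drops.
\end{remark}

\begin{remark}
The force acts on the liquid that is in $\omega$ at each instant. In our solution, every point of the free surface visits $\omega$. For the linearized problem this cannot be avoided. Indeed, if a Stokes flow $w$ with stress-free boundary starts and ends at rest, its displacement $\int_0^Tw\,dt$ solves a stationary Stokes problem. Hence it is smooth near any piece of the boundary that stays away from the force, and cannot be prescribed freely there in a Sobolev space.
\end{remark}

\begin{remark}
We do not treat surface tension, gravity or targets in motion, and we give no bound for the size of the control.
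\end{remark}

We now review earlier work. For parabolic free-boundary problems in one dimension, local results are proved in \cite{BFS,GZ,LTT}. Geshkovski and Maity \cite{GM} obtained local null controllability for the Stefan problem with surface tension in a two-dimensional periodic strip. Court \cite{Cou} proved approximate controllability for a linearized model of two viscous fluids. For inviscid water waves of small amplitude, see \cite{ABH}, and for local results on a rigid body in a viscous fluid, see \cite{IT}. In a fixed domain, the Navier--Stokes equations are locally controllable to trajectories \cite{FGIP}. Global results in small time were obtained under Navier conditions in \cite{Cor,CMS} and, for no-slip walls and with an extra small distributed force, in \cite{CMSZ}. The papers \cite{GH,LSZ} move a marked part of the fluid, approximately, inside a fixed container. We know of no published controllability theorem, even a local one, for the nonlinear system \eqref{NS}.

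The proof has to overcome three difficulties.
\begin{itemize}
\item The shape is an infinite-dimensional unknown, and the equations do not smooth it. We use Coron's return method \cite{Cor}, with a reference motion whose last part is a translation of the target drop. Seen from the drop, the control region sweeps the whole surface. Moving controls were used for a similar purpose in viscoelasticity \cite{CRZ}.

\item We need the null controllability of the Stokes system with stress-free boundary. We follow Lebeau and Robbiano \cite{LR}; see \cite{CL,BT} for Stokes systems with other boundary conditions. Our observability inequality has a non-optimal exponent, but needs only an interior Carleman estimate. Nonhomogeneous terms are treated by the source term method of \cite{LTT}.

\item The reference motion requires a large force in the whole drop. We show that any interior force can be replaced, up to an arbitrarily small error, by a force in $\omega$. Liquid next to the control region is carried into it, pushed there and carried back. As in \cite{Cor,GH}, the carrier is a potential flow. Here it oscillates rapidly and transports by its Stokes drift \cite{CrL}, that is, through Lie brackets \cite{KJ}. This allows it to be negligible outside a small ball, so that it creates no boundary layer. Enlarging the set of available forces step by step is in the spirit of \cite{AS}. We also use the pressure-free formulation of \cite{Ose} and a cancellation of far fields akin to active cloaking \cite{GMO}.
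\end{itemize}

Section~\ref{sec:pre} sets up the problem in a cylindrical domain and states the tools. Section~\ref{sec:ctrl} deals with the linearized problem and then proves Theorem~\ref{main}. The proofs of the tools are in Appendices~\ref{appA}, \ref{appB} and~\ref{appC}.

\section{Preliminaries}\label{sec:pre}

We put $\Omega:=\Omega_1$, $\Gamma:=\partial\Omega$, $Q:=\Omega\times(0,T)$, $T_0:=T/4$ and $T_1:=T/2$. We use the same notation for spaces of scalar and vector functions.

\subsection{A reference trajectory}

Fix $x_0\in\omega\cap\Omega_0$ and $x_1\in\omega\cap\Omega$. Take $r>0$ so small that $B(x_1,4r)\subset\omega\cap\Omega$ and that $\Omega\cap B(y,2r)$ is a Lipschitz domain for all $y\in\Gamma$. Cover $\Gamma$ by balls $B(y_j,r)$ with $y_j\in\Gamma$, $1\le j\le N$, and choose open intervals $I_j$ with disjoint closures contained in $(T_0,T_1)$. Let $a:[T_0,T]\to\R^n$ be smooth, with
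\[
x_1-a(t)\in\ol\Omega\ \text{ for all }t,\qquad a=x_1-y_j\ \text{ in }I_j,\qquad a=0\ \text{ near }T_0\text{ and in }[T_1,T].
\]
We set $\omega_0:=B(x_1,r)$ and
\[
\mc O:=\big(\omega_0\times(T_1,T)\big)\cup\bigcup_{j}\big(\Omega\cap B(y_j,2r)\big)\times I_j .
\]
Thus $y+a(t)\in B(x_1,2r)$ for all $(y,t)\in\mc O$.

\begin{lemma}\label{ref}
There is a smooth solution $(u_*,\pi_*,\Omega_*(\cdot))$ to \eqref{NS}, with a smooth force $f_*$ in place of $f1_\omega$, such that $\Omega_*(t)$ meets $\omega$ for all $t\in[0,T]$ and
\[
\Omega_*(t)=\Omega+a(t),\quad u_*=a'(t),\quad\pi_*=0,\quad f_*=a''(t)\qquad\text{for }t\ge T_0 .
\]
\end{lemma}

\begin{proof}
We first define the domains. In $[0,T/8]$ we take $(\id+\gamma(t)u_0)(\Omega_0)$, dilated about $x_0$ so as to have volume $|\Omega_0|$. Here $\gamma(t)=t$ near $0$, $\gamma=0$ near $T/8$, and $|\gamma|$ is so small that these sets are drops containing $x_0$. Since $\dv u_0=0$, the initial normal velocity is $u_0\cdot\nu$. Next, let $x(s)$ be a smooth path in $\omega$ from $x_0$ to $x_1$, and $y(s)$ a smooth path in $\Omega_0$ from $x_0$ to $Y_1^{-1}(x_1)$. The drops
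\[
x(s)+\big(|\Omega_0|/|Y_s(\Omega_0)|\big)^{1/n}\big(Y_s(\Omega_0)-Y_s(y(s))\big)
\]
join $\Omega_0$ to $\Omega$, have constant volume and contain $x(s)$. We run through them in $[T/8,T_0]$, staying still near both ends. For $t\ge T_0$ we take $\Omega+a(t)$, whose closure contains $x_1$.

The normal velocity $V_\nu$ of this family has zero mean. Let $V$ be the gradient of a harmonic function in $\Omega_*(t)$ with normal derivative $V_\nu$. The field $u_0-V(\cdot,0)$ is divergence-free and tangent to the boundary, and so is its push-forward by the flow of $V$. We multiply this push-forward by a time cutoff, equal to $1$ at $t=0$ and to $0$ for $t\ge T/8$, and add it to $V$. Call the result $V_1$.

Let $\sigma$ be the tangential part of $2\ms D(V_1)\nu$ and $d$ the signed distance to the boundary, with $\nabla d=\nu$. Extend $\sigma$ and $\nu$ as constants along normals, cut $\sigma$ off away from the boundary and set
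\[
u_*:=V_1-\dv\big(\tfrac12d^2(\sigma\otimes\nu-\nu\otimes\sigma)\big)=V_1-d\,\sigma+O(d^2).
\]
This field is divergence-free, has normal trace $V_\nu$ and has no tangential stress. It equals $u_0$ at $t=0$ and $a'(t)$ for $t\ge T_0$, since $\sigma=0$ at those times. Finally, let $\pi_*$ be the harmonic extension of $2\ms D(u_*)\nu\cdot\nu$ and $f_*:=\mc N(u_*)+\nabla\pi_*$.
\end{proof}

Let $X_*$ be the flow of $u_*$ with $X_*(\cdot,T)=\id$. Then $X_*(\Omega,t)=\Omega_*(t)$, $\det\nabla X_*=1$ and $X_*(y,t)=y+a(t)$ for $t\ge T_0$.

\subsection{Reformulation in a cylindrical domain}

Let $\mc Hw$ be the harmonic function in $\Omega$ with the same trace as $w$. The operator $\mc H$ is bounded in $W^{s,p}(\Omega)$ for $1\le s\le2$. Given $(w,q)$ in $Q$, we set
\begin{equation}\label{ALE}
\xi(t):=\int_0^t\mc Hw\,ds,\qquad X:=X_*+\xi,\qquad \widehat w:=u_*\circ X_*+w,\qquad\widehat q:=\pi_*\circ X_*+q .
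\end{equation}
Then $X_t=\widehat w$ on $\Gamma$. If $\xi$ is small in $C([0,T];C^1(\ol\Omega))$, each $X(\cdot,t)$ is an embedding. We put $\ms M:=(\nabla X)^{-1}$ and $J:=\det\nabla X$, write $\Delta_X$ for the Laplacian in the coordinates $X$, and define $\mc F(w,q)$ by
\begin{equation}\label{F}
\begin{aligned}
\mc F_1&:=\widehat w_t+\nabla\widehat w\,\ms M(w-\mc Hw)-\Delta_X\widehat w+\ms M^T\nabla\widehat q,\\
\mc F_2&:=\dv(J\ms M\widehat w)=J\,\mathrm{tr}(\nabla\widehat w\,\ms M),\\
\mc F_3&:=\big(\nabla\widehat w\,\ms M+(\nabla\widehat w\,\ms M)^T-\widehat qI\big)\ms M^T\nu\big|_\Gamma .
\end{aligned}
\end{equation}
The two forms of $\mc F_2$ agree by Piola's identity. The expression $\Delta_X\widehat w$ is a sum of terms $\nabla^2\widehat w$ and $\nabla^2X\,\nabla\widehat w$, with coefficients that are smooth functions of $\nabla X$.

If $\mc F(w,q)=(G,0,0)$ and $w(\cdot,0)=0$, then $\widehat w\circ X^{-1}$ and $\widehat q\circ X^{-1}$ solve \eqref{NS} in the domains $X(\Omega,t)$, with the force $G\circ X^{-1}$. In particular $\mc F(0,0)=(f_*\circ X_*,0,0)$. The target is reached if
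\begin{equation}\label{goal}
w(\cdot,T)=0\ \text{ in }\Omega\qquad\text{and}\qquad\int_0^Tw\,dt=0\ \text{ on }\Gamma .
\end{equation}

\subsection{Linearization and well-posedness}

For $I=(s,s')\subset(0,T)$, let $\bb E(I)$, $\bb G(I)$ and $\bb B(I)$ be the spaces of functions vanishing at $t=s$ in, respectively,
\[
\begin{gathered}
W^{2,1}_p(\Omega\times I),\qquad L^p(I;W^{1,p}(\Omega))\cap W^{1,p}(I;W^{-1,p}(\Omega)),\\
L^p(I;W^{1-\frac1p,p}(\Gamma))\cap W^{\frac12-\frac1{2p},p}(I;L^p(\Gamma)).
\end{gathered}
\]
Their norms are those of the extensions by zero to $t<s$. We set
\[
\bb U(I):=\{(w,q)\in\bb E(I)\times L^p(I;W^{1,p}(\Omega)):\ q|_\Gamma\in\bb B(I)\},\qquad\bb Y(I):=L^p(\Omega\times I)\times\bb G(I)\times\bb B(I),
\]
and omit $I$ when $I=(0,T)$. The space $\bb E$ is continuously embedded in $C([0,T];W^{2-2/p,p}(\Omega))$ and, as $p>n+2$, compactly embedded in $C([0,T];C^1(\ol\Omega))$. Since $W^{1-1/p,p}(\Gamma)$ is an algebra and the time exponent in $\bb B$ is less than $1/2$, the definition of the fractional norm gives
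\begin{equation}\label{mult}
\|mb\|_{\bb B(I)}\le C\big(\|m\|_{L^\infty(I;W^{1,p}(\Omega))}+\|m\|_\infty^{1/2}\|m_t\|_\infty^{1/2}\big)\|b\|_{\bb B(I)} .
\end{equation}

We use the following maximal regularity theorem, see \cite{Sol} and \cite[Chapter~7]{PS}. It also follows from the version in \cite[Section~3]{Shi}, after writing the last two data as the divergence and the normal derivative of elements of $\bb E(I)$.

\begin{theorem}\label{MR}
In any smooth bounded domain, the Stokes operator
\[
\mc S(w,q):=\big(w_t-\Delta w+\nabla q,\ \dv w,\ \ms T(w,q)\nu|_\Gamma\big)
\]
is an isomorphism from $\bb U(I)$ onto $\bb Y(I)$. The norms of $\mc S$ and $\mc S^{-1}$ are bounded independently of $I\subset(0,T)$.
\end{theorem}

Let $\mc L$ be the linearization of $\mc F$ at $(0,0)$ and $\mc R:=\mc F-\mc F(0,0)-\mc L$. The operator $\mc L$ has memory terms, through $\xi$. Each of them is multiplied by $\pi_*\circ X_*$ or by a space derivative of $u_*\circ X_*$ or $\pi_*\circ X_*$. Therefore
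\begin{equation}\label{LS}
\mc L(w,q)=\mc S(w,q)\qquad\text{for }t\ge T_0 .
\end{equation}

\begin{proposition}\label{WP}
The operator $\mc L:\bb U\to\bb Y$ is an isomorphism. If $\mc L(w,q)=0$ in $(0,s)$, then $(w,q)=0$ in $(0,s)$.
\end{proposition}

This is proved in Appendix~\ref{appA}.

\subsection{An observability inequality for the Stokes system}

Let $H:=\{\varphi\in L^2(\Omega):\dv\varphi=0\}$, with norm $\|\cdot\|_2$ and orthogonal projector $P$. Let $A$ be the self-adjoint operator in $H$ given by the form $2\int_\Omega\ms D(\varphi):\ms D(\psi)$ on $H\cap H^1(\Omega)$. It is nonnegative and, by Korn's inequality, has compact resolvent. For $\varphi$ in its domain, elliptic regularity (see \cite{SS} and \cite[Chapter~7]{PS}) gives
\begin{equation}\label{H2}
A\varphi=-\Delta\varphi+\nabla q\ \text{ with }\Delta q=0,\qquad\|\varphi\|_{H^2(\Omega)}\le C(\|A\varphi\|_2+\|\varphi\|_2).
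\end{equation}
If $\mc S(w,q)=(c,0,0)$, then $w'+Aw=Pc$. We denote by $E_\lambda$ the span of the eigenfunctions with eigenvalue at most $\lambda$, and by $P_\lambda$ the orthogonal projector of $L^2(\Omega)$ onto it.

\begin{lemma}\label{obs}
There is $\lambda_0\ge1$ such that, for all $\lambda\ge\lambda_0$ and $\varphi\in E_\lambda$,
\[
\|\varphi\|_2^2\le e^{\lambda^{3/4}}\int_0^{1/\lambda}\!\!\int_{\omega_0}|e^{-tA}\varphi|^2\,dx\,dt .
\]
\end{lemma}

This is proved in Appendix~\ref{appB}.

\subsection{Relocation of interior forces}

The last tool concerns only the differential operator $\mc N$. Let $\bb W:=W^{2,1}_p(\R^n\times(0,T))$, and let $\|\cdot\|_p$ be the norm of $L^p(\R^n\times(0,T))$. We call a map {\it weakly continuous} if it sends weakly convergent sequences to weakly convergent sequences, with the corresponding limits.

\begin{proposition}\label{reloc}
Let $\mc Q\subset\R^n\times(0,T)$ be a bounded open set whose nonempty time sections are connected and meet $\omega$. For each compact set $\mc K_0\subset\mc Q$ there is a compact set $\mc K\subset\mc Q$ with the following property. For all $M,\eta>0$, there is a weakly continuous map with bounded range
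\[
(v,g)\longmapsto(z,\varpi,h,e)\in\bb W\times L^p(0,T;W^{1,p}(\R^n))\times L^p\times L^p,
\]
defined for $\|v\|_{\bb W}+\|g\|_p\le M$ and $\supp g\subset\mc K_0$, such that $z,\varpi,h,e$ are supported in $\mc K$,
\begin{equation}\label{rel}
\mc N(v+z)+\nabla\varpi=\mc N(v)-g+h+e,\qquad\dv z=0,\qquad\|e\|_p\le\eta,
\end{equation}
and $h$ is supported in $\omega\times(0,T)$.
\end{proposition}

This is proved in Appendix~\ref{appC}. Note that $z$ and $h$ are very large when $\eta$ is small, but $\mc K$ does not depend on $\eta$.

\section{Exact controllability to the equilibria}\label{sec:ctrl}

\subsection{Controllability of the linearized problem}

\subsubsection{Null controllability of the Stokes system}

\begin{proposition}\label{null}
For each $\tau\in(0,T]$ there is a linear map $w_0\mapsto c$ from $H$ to $L^\infty(\omega_0\times(0,\tau))$, of norm at most $C\exp(C\tau^{-4})$, such that the solution to $w'+Aw=P(c1_{\omega_0})$, $w(0)=w_0$, satisfies $w(\tau)=0$.
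\end{proposition}

\begin{proof}
Split $(0,\tau)$ into consecutive intervals of lengths $\tau_i=2^{-i}\tau$, $i\ge1$. Put $\lambda_i:=\Lambda\tau_i^{-5}$, with $\Lambda$ so large that $\lambda_i\ge\max(\lambda_0,2/\tau_i)$. Consider the $i$-th interval, with time counted from its left end. Let $\lambda=\lambda_i$ and let $w_i$ be the state at that end. By Lemma~\ref{obs}, the operator
\[
\mc G:=\int_0^{1/\lambda}e^{-tA}P_\lambda1_{\omega_0}e^{-tA}\,dt
\]
satisfies $\mc G\ge e^{-\lambda^{3/4}}$ in $E_\lambda$. We take $c(t):=-e^{-(1/\lambda-t)A}\mc G^{-1}e^{-A/\lambda}P_\lambda w_i$ for $t<1/\lambda$, and $c:=0$ in the rest of the interval. Then $P_\lambda w(1/\lambda)=0$. By \eqref{H2} and the embedding $H^2\subset L^\infty$,
\[
\|c\|_\infty\le K_i\|w_i\|_2,\qquad K_i:=C\lambda_ie^{\lambda_i^{3/4}}\le\exp(C\Lambda^{3/4}\tau_i^{-4}).
\]
The remaining modes decay freely for a time at least $\tau_i/2$. Hence, for large $\Lambda$,
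\[
\|w_{i+1}\|_2\le CK_ie^{-\lambda_i\tau_i/2}\|w_i\|_2\le\exp(-\Lambda\tau_i^{-4}/4)\|w_i\|_2 .
\]
Increasing $\Lambda$, we also get $K_{i+1}\|w_{i+1}\|_2\le\|w_i\|_2\le\|w_0\|_2$. Thus $w_i\to0$ and $\|c\|_\infty\le K_1\|w_0\|_2$.
\end{proof}

\subsubsection{Control of the displacement of the surface}

We now produce a prescribed displacement of $\Gamma$, one piece at a time. The flux of this displacement requires an artificial source of mass, which will disappear in the nonlinear problem.

\begin{proposition}\label{disp}
There are a function $\phi\in\bb G$ with $\iint_Q\phi=1$ and a bounded linear map $b\mapsto(w,q,c,\mu)$ from $W^{2-1/p,p}(\Gamma)$ to $\bb U\times L^p(\mc O)\times\R$ such that $(w,q)$ vanishes for $t\notin(T_0,T_1)$ and
\[
\mc L(w,q)=(c1_{\mc O},\mu\phi,0),\qquad\int_0^Tw\,dt=b\ \text{ on }\Gamma .
\]
\end{proposition}

\begin{proof}
Suppose first that $b$ is supported in $B(y_j,r)$, and put $\Omega^j:=\Omega\cap B(y_j,2r)$. Let $(\tau_k)$ be an orthonormal tangent frame. By the trace theorem there is $\psi\in W^{2,p}(\Omega)$, supported in $B(y_j,3r/2)$ and depending linearly and continuously on $b$, such that
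\[
\psi=b,\qquad\partial_\nu\psi=-\sum_k\big[(\partial_{\tau_k}b\cdot\tau_k)\nu+(\partial_{\tau_k}b\cdot\nu)\tau_k\big]\qquad\text{on }\Gamma .
\]
Then $\dv\psi=0$ and $\ms D(\psi)\nu\cdot\tau_k=0$ on $\Gamma$. In particular $\dv\psi\in W^{1,p}_0(\Omega^j)$, and its integral is the flux $\int_\Gamma b\cdot\nu$. If the flux is zero, Bogovskii's operator \cite[Section~III.3]{Gal} gives a field in $W^{2,p}_0(\Omega^j)$ with the same divergence, which we subtract from $\psi$. In either case, extend $\nu$ smoothly to $\ol\Omega$ and put $\kappa:=2\ms D(\psi)\nu\cdot\nu$. Then $\ms T(\psi,\kappa)\nu=0$ on $\Gamma$.

Take $\beta_j\in C_c^\infty(I_j)$ with integral $1$ and $(w,q):=\beta_j(t)(\psi,\kappa)$. By \eqref{LS}, we have $\mc L(w,q)=(c,\beta_j\dv\psi,0)$ with $c=0$ outside $\Omega^j\times I_j$, and $\int_0^Tw\,dt=b$ on $\Gamma$.

For general $b$, fix smooth fields $\ell_j$ on $\Gamma$ with unit flux and support in $B(y_j,r)$. Since $\Gamma$ is connected, any two of the sets $\Gamma\cap B(y_j,r)$ are joined by a chain of overlapping ones. So $\ell_j-\ell_1$ is a sum of smooth fields with zero flux, each supported in one ball. With a partition of unity, we can therefore write
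\[
b=\mu\ell_1+\sum_jb_j,\qquad\mu=\int_\Gamma b\cdot\nu,\qquad\supp b_j\subset B(y_j,r),\qquad\int_\Gamma b_j\cdot\nu=0,
\]
with $b_j$ linear and continuous in $b$. We add the corresponding solutions. The function $\phi$ is $\beta_1\dv\psi$, where $\psi$ is the lift of $\ell_1$.
\end{proof}

\subsubsection{Controllability with nonhomogeneous terms}

Let $\rho(t):=\exp((T-t)^{-5})$. We introduce the reflexive Banach spaces
\[
\bb U_\rho:=\Big\{(w,q):\ \rho^4(w,q)\in\bb U,\ \int_0^Tw\,dt=0\text{ on }\Gamma\Big\},\qquad\bb Y_\rho:=\{D:\ \rho^6D\in\bb Y\},
\]
with the norms $\|\rho^4(w,q)\|_{\bb U}$ and $\|\rho^6D\|_{\bb Y}$. The elements of $\bb U_\rho$ satisfy \eqref{goal}.

\begin{proposition}\label{lin}
There is a bounded linear map $D\mapsto(w,q,c,\mu)$ from $\bb Y_\rho$ to $\bb U_\rho\times L^p(\mc O)\times\R$ such that $\mc L(w,q)=D+(c1_{\mc O},\mu\phi,0)$.
\end{proposition}

\begin{proof}
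Let $\vartheta:=(5/4)^{1/15}$ and $t_k:=T-(T/2)\vartheta^{-k}$, so that $\rho(t_{k+3})^4=\rho(t_k)^5$. Take a smooth partition of unity $(\theta_k)_{k\ge0}$ of $[0,T)$ with $\supp\theta_0\subset[0,t_2)$, $\supp\theta_k\subset(t_k,t_{k+2})$ for $k\ge1$, and $|\theta_k'|\le C\vartheta^k$. Multiplication by a Lipschitz function of $t$ is bounded in $\bb U$ and $\bb Y$. Hence
\[
\|\theta_kD\|_{\bb Y}\le C\vartheta^{6k}\rho(t_k)^{-6}\|D\|_{\bb Y_\rho}.
\]
After time $t_{k+2}$, the velocity of $\mc L^{-1}(\theta_kD)$ solves $w'+Aw=0$, by \eqref{LS}. Let $c_k$ be the control in $\omega_0\times(t_{k+2},t_{k+3})$ given by Proposition~\ref{null} for its value at $t_{k+2}$, and set
\[
U_k:=\mc L^{-1}\big(\theta_kD+(c_k,0,0)\big).
\]
By Proposition~\ref{WP}, adding $c_k$ does not change the solution before $t_{k+2}$. So $U_k$ vanishes for $t\ge t_{k+3}$. Since $t_{k+3}-t_{k+2}$ is a fixed multiple of $T-t_k$, we find
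\[
\|\rho^4U_k\|_{\bb U}+\|c_k\|_\infty\le C\vartheta^{12k}\exp\big(C(T-t_k)^{-4}-(T-t_k)^{-5}\big)\|D\|_{\bb Y_\rho}.
\]
The right-hand side is summable. Thus $(w,q):=\sum U_k$ and $c:=\sum c_k$ solve the equation with $\mu=0$, and $\rho^4(w,q)\in\bb U$. It remains to add the solution given by Proposition~\ref{disp} for $b=-\int_0^Tw|_\Gamma\,dt$.
\end{proof}

\subsection{Controllability of the nonlinear system}

\subsubsection{Controllability with an auxiliary force}

\begin{lemma}\label{rem}
In a small closed ball of $\bb U_\rho$ centered at $0$, the map $\mc R$ takes values in $\bb Y_\rho$, is weakly continuous and satisfies
\[
\|\mc R(U)-\mc R(U')\|_{\bb Y_\rho}\le C\big(\|U\|_{\bb U_\rho}+\|U'\|_{\bb U_\rho}\big)\|U-U'\|_{\bb U_\rho}.
\]
\end{lemma}

\begin{proof}
Let $\bb A$ be the Banach algebra of the $m\in L^\infty(0,T;W^{1,p}(\Omega))$ with $m_t\in L^\infty(Q)$. Its elements are multipliers of $L^p(0,T;W^{1,p})$, of $W^{1,p}(0,T;L^p)$ and, by \eqref{mult}, of $\bb B$. Those that vanish at $t=0$ have traces in $\bb B$.

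For $U=(w,q)\in\bb U_\rho$ we have $\xi(t)=-\int_t^T\mc Hw\,ds$. Hence $\|\xi(t)\|_{W^{2,p}}\le C\rho(t)^{-4}\|U\|_{\bb U_\rho}$. Also, $\rho^4\xi_t=\mc H(\rho^4w)$ is bounded in $C^1(\ol\Omega)$, uniformly in $t$. It follows that
\[
\|\rho^3\nabla\xi\|_{\bb A}+\|\rho^3\mc Hw\|_\infty+\|\rho^3U\|_{\bb U}\le C\|U\|_{\bb U_\rho}.
\]
Apply Taylor's formula to the functions of $\nabla X$ in \eqref{F}. Then $\mc R(U)$ is a finite sum of products. Each consists of a coefficient in $\bb A$, which depends smoothly on $\nabla\xi\in\bb A$, and at least two factors that are linear in $U$. More precisely:
\begin{itemize}
\item In $\mc R_1$, the factors are among $\nabla\xi,w,\mc Hw,\nabla w$, which are bounded, with at most one of $\nabla^2\xi,\nabla^2w,\nabla q$, which are in $L^p(Q)$.
\item In $\mc R_2$, they are $\nabla\xi$ and one of $\nabla\xi,\nabla w$. This gives the bound in $L^p(0,T;W^{1,p})$. Moreover, $\mc R_2$ is the divergence of products of $\nabla\xi$ with one of $\nabla\xi,w$. This gives the bound in $W^{1,p}(0,T;W^{-1,p})$.
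\item In $\mc R_3$, they are $\nabla\xi$ and one of $\nabla\xi,\nabla w,q$, whose traces are in $\bb B$.
\end{itemize}
Giving the weight $\rho^3$ to each of two factors, we obtain the estimate.

If $U_k\rightharpoonup U$, then $\nabla\xi_k,w_k,\mc Hw_k,\nabla w_k$ converge uniformly, by compactness. Each product contains at most one other factor, which converges weakly. So $\mc R(U_k)\to\mc R(U)$ as distributions and, being bounded, weakly in $\bb Y_\rho$.
\end{proof}

We identify $L^p(\Omega\times(0,T_1))$ with a subspace of $L^p(Q)$, by extension by zero.

\begin{proposition}\label{nonlin}
There is $\delta>0$ such that, for each $F\in L^p(\Omega\times(0,T_1))$ of norm at most $\delta$, there are $U_F\in\bb U_\rho$ and $c_F\in L^p(\mc O)$ with
\[
\mc F(U_F)=(f_*\circ X_*+F+c_F1_{\mc O},0,0).
\]
The map $F\mapsto U_F$ is Lipschitz and weakly continuous. Moreover, if $X_F$ is the corresponding map \eqref{ALE}, each $X_F(\cdot,t)$ is an embedding, $X_F(\Omega,t)$ meets $\omega$, and $X_F(y,t)\in\omega$ for all $(y,t)\in\mc O$.
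\end{proposition}

\begin{proof}
Let $\mc M(D)$ be the pair $(w,q)$ given by Proposition~\ref{lin}. By Lemma~\ref{rem}, the map $U\mapsto\mc M((F,0,0)-\mc R(U))$ is a contraction in a small closed ball of $\bb U_\rho$ if $\delta$ is small. Its fixed point $U_F$ is Lipschitz in $F$, and $U_0=0$. If $F_k\rightharpoonup F$, every weak limit point of $U_{F_k}$ is a fixed point for $F$, so $U_{F_k}\rightharpoonup U_F$.

For small $\delta$, $X_F$ is close to $X_*$ in $C([0,T];C^1(\ol\Omega))$. The last assertions follow from this, Lemma~\ref{ref}, the compactness of $[0,T]$ and the definition of $\mc O$.

So far we have $\mc F(U_F)=(f_*\circ X_*+F+c_F1_{\mc O},\mu\phi,0)$. Since $X_t=\widehat w$ on $\Gamma$,
\[
\frac d{dt}|X(\Omega,t)|=\int_\Gamma J\ms M\widehat w\cdot\nu=\int_\Omega\mc F_2=\mu\int_\Omega\phi .
\]
Integrating in time and using $\xi(0)=\xi(T)=0$, we get $\mu=|\Omega_1|-|\Omega_0|=0$.
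\end{proof}

\subsubsection{Proof of Theorem~\ref{main}}

The force $f_*$ vanishes for $t\ge T_1$. So there is $G\in C_c^\infty(\Omega\times(0,T_1))$ such that $F_0:=G-f_*\circ X_*$ has norm at most $\delta/2$ in $L^p$. For $F$ near $F_0$, we write
\[
v_F:=\widehat w_F\circ X_F^{-1},\qquad\pi_F:=\widehat q_F\circ X_F^{-1},\qquad g_F:=G\circ X_F^{-1},
\]
with $g_F$ extended by zero.

The open set $\mc Q:=\{(x,t):0<t<T_1,\ x\in X_{F_0}(\Omega,t)\}$ satisfies the assumptions of Proposition~\ref{reloc}. Let $\mc K_0\subset\mc Q$ be a compact neighborhood of $\supp g_{F_0}$, and let $\mc K$ be given by that proposition. Take $\chi\in C_c^\infty(\mc Q)$ equal to $1$ near $\mc K\cup\mc K_0$.

Let $\mc C$ be the closed ball of $L^p(\Omega\times(0,T_1))$ with center $F_0$ and radius $\delta'\le\delta/2$. The map $F\mapsto X_F$ is Lipschitz with values in $C([0,T];C^1(\ol\Omega))$. Thus we can fix $\delta'$ so that, for all $F\in\mc C$, we have $\supp g_F\subset\mc K_0$ and each time section of $\supp\chi$ lies in $X_F(\Omega,t)$. By the chain rule, there is $M$ such that $\|\chi v_F\|_{\bb W}+\|g_F\|_p\le M$ for all $F\in\mc C$.

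We apply Proposition~\ref{reloc} with this $M$ and a small $\eta$. Let $(z_F,\varpi_F,h_F,e_F)$ be the image of $(\chi v_F,g_F)$, and set
\[
\Theta(F):=F_0-e_F\circ X_F .
\]
The Jacobians of the $X_F$ are uniformly bounded from below, so $\Theta(\mc C)\subset\mc C$ if $\eta$ is small enough.

Let us check that $\Theta$ is weakly continuous. If $F_k\rightharpoonup F$, then $X_{F_k}\to X_F$ in $C([0,T];C^1(\ol\Omega))$ and $\widehat w_{F_k}\to\widehat w_F$ uniformly. Hence $\chi v_{F_k}$ and $g_{F_k}$ converge uniformly and, being bounded, weakly in $\bb W$ and $L^p$. Therefore $e_{F_k}\rightharpoonup e_F$. For any test function $\varphi$,
\[
\iint_Q(e_{F_k}\circ X_{F_k})\cdot\varphi=\iint_{\mc K}e_{F_k}\cdot(\varphi/J_{F_k})\circ X_{F_k}^{-1},
\]
and the last factor converges uniformly. This shows that $\Theta(F_k)\rightharpoonup\Theta(F)$.

In the weak topology, the convex set $\mc C$ is compact and metrizable. By the Schauder--Tychonoff theorem, $\Theta$ has a fixed point $F$. For this $F$, in the domains $\Omega(t):=X_F(\Omega,t)$,
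\[
\mc N(v_F)+\nabla\pi_F=g_F-e_F+(c_F1_{\mc O})\circ X_F^{-1}.
\]
Put $u:=v_F+z_F$ and $\pi:=\pi_F+\varpi_F$. Since $\chi=1$ near the support of $z_F$, \eqref{rel} gives $\dv u=0$ and
\[
\mc N(u)+\nabla\pi=h_F+(c_F1_{\mc O})\circ X_F^{-1}.
\]
The right-hand side belongs to $L^p$ and vanishes outside $\omega$. The corrections $z_F$ and $\varpi_F$ vanish near the free surface, near $t=0$ and for $t\ge T_1$. So $(u,\pi,\Omega(\cdot))$ is a strong solution to \eqref{NS}. By \eqref{goal}, $\Omega(T)=\Omega_1$ and $u(\cdot,T)=0$. \hfill$\Box$

\begin{appendices}

\section{Proof of Proposition~\ref{WP}}\label{appA}

For $s\in[0,T]$, let $\mc L^s$ be the operator obtained from \eqref{F} by putting $X=X_*(\cdot,s)$ and $(\widehat w,\widehat q)=(w,q)$ and dropping the convective term. It is the Stokes operator of $\Omega_*(s)$ written in $\Omega$, up to a smooth positive factor in the boundary condition. By Theorem~\ref{MR}, it is an isomorphism from $\bb U(I)$ onto $\bb Y(I)$. It depends continuously on $s$ in operator norm, uniformly in $I$. So its inverse is bounded uniformly in $s$ and $I$.

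Let $I=(s,s+\tau)$ and $(w,q)\in\bb U(I)$, extended by zero to $t<s$. From $w(s)=\xi(s)=0$ and interpolation, we get
\[
\|w\|_{L^p(I;W^{1,p})}+\|\xi\|_{L^p(I;W^{2,p})}+\|\nabla\xi_t\|_{L^p(\Omega\times I)}+\|\nabla\xi|_\Gamma\|_{\bb B(I)}\le C\tau^{1/2}\|w\|_{\bb E(I)} .
\]
This bounds all the terms of $\mc L-\mc L^s$ that contain $\xi$, as well as the convective ones. In the second component we use the divergence form for the norm in $W^{1,p}(I;W^{-1,p})$, and the other form for the norm in $L^p(I;W^{1,p})$.

The remaining terms are those of $\mc L^s$, with each coefficient replaced by a smooth one that vanishes at $t=s$. They are $O(\tau)$ in the first two components and, by \eqref{mult}, $O(\tau^{1/2})$ in the third. Hence $\|\mc L-\mc L^s\|\le C\tau^{1/2}$, and $\mc L:\bb U(I)\to\bb Y(I)$ is invertible for $\tau\le\tau_0$, with $\tau_0$ independent of $s$.

The value of $\mc L(w,q)$ in $(0,s)$ depends only on $(w,q)$ in $(0,s)$. The uniqueness assertion thus follows in steps of length $\tau_0$. For existence, suppose that $U\in\bb U$ solves $\mc LU=D$ in $(0,s)$. Then $D-\mc LU$ restricts to an element of $\bb Y(I)$, with $I=(s,s+\tau_0)\cap(0,T)$. We solve for it in $I$, extend the solution by zero to the left and by reflection to the right, and add it to $U$. After finitely many steps we reach $T$. \hfill$\Box$

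\section{Proof of Lemma~\ref{obs}}\label{appB}

Let $d(x):=\dist(x,\Gamma)$ and let $\omega_1\subset\subset\omega_0$ be a ball. We use the classical elliptic Carleman inequality, see \cite{FI,IP}: there is $\Psi\in C^2(\ol\Omega)$, with $C^{-1}d\le\Psi\le Cd$, such that
\begin{equation}\label{carl}
\tau^3\int_\Omega e^{2\tau\Psi}|Z|^2\le C\int_\Omega e^{2\tau\Psi}|\Delta Z|^2+C\tau^3\int_{\omega_1}e^{2\tau\Psi}|Z|^2
\end{equation}
for all large $\tau$ and all $Z\in C_c^\infty(\Omega)$. Here $\Psi=e^{\Lambda\eta_0}-1$, where $\Lambda$ is large and $\eta_0$ is the Fursikov--Imanuvilov function. By summation, \eqref{carl} holds for $\ell^2$-valued functions.

Let $\varphi\in E_\lambda$ with $\|\varphi\|_2=1$, and put $O^2:=\int_0^1\|e^{-sA/\lambda}\varphi\|^2_{L^2(\omega_0)}\,ds$. Take a Gevrey function $\theta\ge0$, compactly supported in $(0,1)$, with integral $1$ and $\|\theta^{(k)}\|_\infty\le C^{k+1}(k!)^2$. Define
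\[
\psi:=\int_0^1\theta(s)e^{-sA/\lambda}\varphi\,ds,\qquad\psi_k:=(A/\lambda)^k\psi=\int_0^1\theta^{(k)}(s)e^{-sA/\lambda}\varphi\,ds .
\]
Then $\|\psi\|_2\ge1/e$, $\|\psi_k\|_2\le1$ and
\begin{equation}\label{psik}
\|\psi_k\|_{L^2(\omega_0)}\le C^{k+1}(k!)^2O .
\end{equation}
By \eqref{H2}, the functions $y_k:=\Delta\psi_k$ satisfy $\|y_k\|_{L^2}\le C\lambda$ and $\Delta y_k=-\lambda y_{k+1}$; the pressure has disappeared. Therefore $Z:=(\psi,y_0,y_1/2,y_2/4,\dots)$ has smooth components and
\[
|\Delta Z|\le2\lambda|Z|\ \text{ in }\Omega,\qquad\|Z\|_{L^2(\Omega)}\le C\lambda .
\]

Let $\tau:=C_1\lambda^{2/3}$. Take a cutoff $\chi$ with $\chi=0$ for $d<1/\tau$, $\chi=1$ for $d>2/\tau$ and $|\nabla^j\chi|\le C\tau^j$ for $j\le2$. Caccioppoli's inequality gives $\|[\Delta,\chi]Z\|_{L^2}\le C\tau^2\lambda$, and $e^{\tau\Psi}$ is bounded on the support of this commutator. Apply \eqref{carl} to $\chi Z$, with $C_1$ so large that the term $\chi\Delta Z$ is absorbed. We obtain
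\begin{equation}\label{B1}
\|e^{\tau\Psi}\chi\psi\|_{L^2(\Omega)}\le C\tau^{1/2}\lambda+Ce^{C\tau}\|Z\|_{L^2(\omega_1)} .
\end{equation}

The function $\psi$ cannot concentrate in a layer much thinner than $\lambda^{-1/2}$. Indeed, the trace inequality on parallel surfaces and Korn's inequality give
\[
\int_{\{d<\delta\}}|\psi|^2\le C\delta\|\psi\|_2\|\psi\|_{H^1}\le C\delta\lambda^{1/2}.
\]
With $\delta=c\lambda^{-1/2}$ and $c$ small, we get $\|\psi\|_{L^2(\{d>\delta\})}\ge1/4$. For large $\lambda$ we have $\delta>2/\tau$, so the left-hand side of \eqref{B1} is at least $\frac14\exp(c'\lambda^{1/6})$. It absorbs the first term on the right, and hence $1\le e^{C\tau}\|Z\|^2_{L^2(\omega_1)}$.

Let $\chi_0\in C_c^\infty(\omega_0)$ be nonnegative and equal to $1$ in $\omega_1$. Interior elliptic estimates give $\|\Delta(\chi_0y_k)\|_{L^2}\le C\lambda^2$. Thus
\[
\|y_k\|^2_{L^2(\omega_1)}\le\int\chi_0y_k\cdot\Delta\psi_k=\int\Delta(\chi_0y_k)\cdot\psi_k\le C\lambda^2\|\psi_k\|_{L^2(\omega_0)} .
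\]
We use \eqref{psik} for $k\le K$ and $\|\psi_k\|_2\le1$ for $k>K$. This yields
\[
1\le Ce^{C\tau}\lambda^2\big(4^{-K}+C^{K}(K!)^2O\big).
\]
Taking for $K$ the integer part of a large multiple of $\tau$, we find $O\ge\exp(-C\lambda^{2/3}\log\lambda)$. So $O^2/\lambda\ge e^{-\lambda^{3/4}}$ for large $\lambda$, which is the assertion. \hfill$\Box$

\section{Proof of Proposition~\ref{reloc}}\label{appC}

The notation in this appendix is independent of the rest of the paper. We write $B_R:=B(0,R)$. In the basic step, forces are available in the ball $\mc D:=B(2e_1,5)$, which contains $\ol{B_2}$, and we make them available near the point $x^\circ:=2e_1+5e_2\in\partial\mc D$. All constants are independent of the small parameter $\eps$.

\subsection{An almost potential flow with compact support}

\begin{lemma}\label{stir}
There is $R_1>0$ with the following property. Given $\sigma_0>0$, there are a ball $V$ centered at $x^\circ$ and a compact set $\mc D'\subset\mc D$ such that, for all small $\eps$, there exist a smooth divergence-free field $U(x,t)$ and a smooth family $\Phi_t$ of diffeomorphisms of $\R^n$ satisfying:
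\begin{enumerate}
\item[(a)] $U$ and $\Phi-\id$ are supported in $\ol{B_{R_1/2}}\times(0,\eps)$.
\item[(b)] $\|\Phi_t-\id\|_{C^1}\le\sigma_0$ and $\|\Phi_t-\id\|_{C^3}\le C$.
\item[(c)] $\Phi_t(V)\subset\mc D'$ for $\eps/3\le t\le2\eps/3$.
\item[(d)] The velocity $W:=\partial_t\Phi\circ\Phi^{-1}$ satisfies $|W-U|\le C$ and $|W|+|\nabla W|+|U|\le\eps^{-4}$.
\item[(e)] $U=\nabla\phi_1+k_1+r_1$, where $\phi_1,k_1,r_1$ are smooth and supported as in (a), $k_1=0$ outside $\ol{B_2}$, and $|r_1|+|\nabla r_1|+|\nabla^2r_1|+|\partial_tr_1|\le\eps^5$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\sc 1. Multipoles.} Let $\zeta:=(x_1+ix_2)/|x|^2$ and $\theta_j:=|x|^{2-n}\zeta^j$. This is the Kelvin transform of $(x_1+ix_2)^j$. So it is harmonic for $x\ne0$ and homogeneous of degree $2-n-j$. For $|x|\ge1$, we have $|\nabla^m\theta_j|\le C_mj^m|x|^{-j}$. Let $\chi$ be a radial cutoff, supported in $\{1\le|x|\le R_1/2\}$ and equal to $1$ in $\{2\le|x|\le R_1/4\}$. For $l\ge1$ and $j=l+2$, set
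\[
Z_l:=(j\chi-x\cdot\nabla\chi)\nabla\theta_j+(2-n-j)\theta_j\nabla\chi .
\]
Euler's identity for $\theta_j$ gives $\dv Z_l=0$. Moreover, $Z_l-\nabla(j\chi\theta_j)$ is supported in $\supp\nabla\chi$.

Both $Z_l/\zeta^{l+1}$ and $\nabla Z_l/\zeta^l$ are polynomials in $l$, of degrees $2$ and $3$, with smooth compactly supported coefficients. With $s:=|\zeta|^2$, it follows that
\begin{equation}\label{brk}
\mathrm{Im}\big((\ol{Z_l}\cdot\nabla)Z_l\big)=s^l\sum_{m=0}^5l^m\,\Xi_m(x),
\end{equation}
where the smooth fields $\Xi_m$ do not depend on $l$ and are supported in $\supp\chi$. Where $\chi=1$, the leading coefficient is
\[
\Xi_5=|x|^{4-2n}|\nabla\zeta|^2\,\mathrm{Im}(\ol\zeta\nabla\zeta)=|x|^{-2n}|\nabla\zeta|^2(x_1e_2-x_2e_1).
\]
In particular $\Xi_5(x^\circ)\cdot e_2>0$, and $e_2$ is the outer normal to $\mc D$ at $x^\circ$.

{\sc 2. The drift.} We have $s(x^\circ)=1/29$. Take $\varrho\in C^\infty([0,1])$ vanishing in $[0,1/30]$ and equal to $-(\log(29s))^5/120$ near $1/29$. Its Bernstein polynomial of degree $30K$ is
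\[
P_K(s):=\sum_{m=0}^{30K}\varrho\Big(\frac m{30K}\Big)\binom{30K}ms^m(1-s)^{30K-m}=\sum_{l=K}^{30K}c_ls^l,\qquad\sum_l|c_l|\le3^{30K}\|\varrho\|_\infty .
\]
Bernstein polynomials converge together with their derivatives \cite{Lor}, so $P_K\to\varrho$ in $C^8([0,1])$. Since $0\le s\le1$ in $\supp\chi$, \eqref{brk} gives the convergence in $C^3(\R^n)$
\[
S_K:=\sum_lc_l\,\mathrm{Im}\big((\ol{Z_l}\cdot\nabla)Z_l\big)=\sum_{m=0}^5\big((s\partial_s)^mP_K\big)\,\Xi_m\longrightarrow S:=\sum_{m=0}^5\big((s\partial_s)^m\varrho\big)\,\Xi_m .
\]
The vector $S(x^\circ)=-\Xi_5(x^\circ)$ points strictly into $\mc D$.

{\sc 3. Oscillations.} Let $K$ be the integer part of $\frac1{102}\log(1/\eps)$, and put $\delta:=\eps^2$ and $L:=\eps^{-1/3}$. Define
\[
Y(x,\vartheta):=\sum_{l=K}^{30K}\Big(c_l\cos(l\vartheta)\,\mathrm{Re}\,Z_l(x)+\frac2l\sin(l\vartheta)\,\mathrm{Im}\,Z_l(x)\Big),
\]
and denote $\partial_\vartheta$ by a prime. The mean of $(Y\cdot\nabla)Y'$ over a period is $S_K$. So $Y_2:=\int_0^\vartheta((Y\cdot\nabla)Y'-S_K)$ is periodic in $\vartheta$. Since $3^{30}<e^{34}$, for small $\eps$ we have $\|Y\|_{C^6}\le e^{34K}\le L$, and $Y_2$ is $O(L^2)$ in $C^3$. Put
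\[
H_\tau:=\id+\delta Y(\cdot,\tau/\delta^2)+\delta^2Y_2(\cdot,\tau/\delta^2),\qquad\Psi_\tau:=H_\tau\circ\exp(\tau S_K)\circ H_0^{-1},
\]
where $\exp$ denotes the flow. As $\eps\to0$, $H_\tau\to\id$ in $C^3$, uniformly in $\tau$. Hence $\Psi_\tau$ is a diffeomorphism with $\Psi_0=\id$, and $\Psi_\tau-\id$ is bounded in $C^3$ for $0\le\tau\le1$. Its velocity is $(\partial_\tau H_\tau+\nabla H_\tau S_K)\circ H_\tau^{-1}$. By the definition of $Y_2$ and Taylor's formula, uniformly in $x$,
\[
\begin{aligned}
\partial_\tau H_\tau+\nabla H_\tau S_K&=\delta^{-1}Y'+(Y\cdot\nabla)Y'+O(\delta L),\\
\delta^{-1}Y'\circ H_\tau&=\delta^{-1}Y'+(Y\cdot\nabla)Y'+O(\delta L^3).
\end{aligned}
\]
Thus the velocity of $\Psi_\tau$ is $\delta^{-1}Y'(\cdot,\tau/\delta^2)+O(\eps)$.

Take $\gamma\in C_c^\infty(0,1)$ with $0\le\gamma\le1$ and $\gamma=1$ in $[1/3,2/3]$. For a small fixed $\sigma>0$, set
\[
\tau(t):=\sigma\gamma(t/\eps),\qquad\Phi_t:=\Psi_{\tau(t)},\qquad U(x,t):=\dot\tau(t)\,\delta^{-1}Y'(x,\tau(t)/\delta^2).
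\]
Then (a) holds, and so does (d), because $|\dot\tau|\le C/\eps$ and $\eps^{-3}L\ll\eps^{-4}$. Choose $\sigma$ so small that (b) holds and $\exp(\sigma S)(x^\circ)\in\mc D$. Since $\Psi_\sigma\to\exp(\sigma S)$ uniformly, we get (c).

For (e), split each $Z_l$ into $\nabla(j\chi\theta_j)$, a part supported in $\ol{B_2}$ and a part supported in $\{|x|\ge R_1/4\}$. The last parts add up to $r_1$. A time derivative costs a factor $O(\eps^{-5})$, so the quantity in (e) is at most $C\eps^{-8}L(R_1/4)^{-K}$. This is below $\eps^5$ for small $\eps$ if $\log(R_1/4)=15\cdot102$.
\end{proof}

\subsection{Cancellation of the far field}

Set $\alpha:=1/(4p)$. The next lemma provides a substitute for the Leray projector that preserves compact supports.

\begin{lemma}\label{cloak}
There is $R_2>R_1$ such that, for all small $\eps$, there is a linear map $m\mapsto(\phi_2,k_2,r_2)$, defined on the fields $m\in L^p(\R^n)$ supported in $\ol{B_{R_1}}$, with the following properties. The field $\Pi m:=m+\nabla\phi_2+k_2+r_2$ is divergence-free. The functions $\phi_2$ and $r_2$ are supported in $\ol{B_{R_2}}$, and $k_2$ is supported in $\ol{B_2}$. The map is bounded from $W^{j,p}$ to $W^{j+1,p}\times W^{2,p}\times W^{2,p}$ for $j=0,1,2$, and
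\[
\|\Pi m\|_{L^p}\le\eps^{-\alpha}\|m\|_{L^p},\qquad\|r_2\|_{W^{2,p}}\le\eps^5\|m\|_{L^p}.
\]
\end{lemma}

\begin{proof}
Let $E$ be the fundamental solution of $\Delta$ and $\psi:=E*\dv m$. Consider the multipoles
\[
\psi_l(x):=\sum_{|\beta|=l}\frac{(-1)^l}{\beta!}\,\partial^\beta\nabla E(x)\cdot\int y^\beta m(y)\,dy,
\]
which are harmonic for $x\neq0$. Cauchy's estimates for $\nabla E$ give $C_0=C_0(n)\ge2$ such that
\[
|\nabla^j\psi_l(x)|\le C(C_0R_1/|x|)^l|x|^{1-n-j}\|m\|_{L^p}\qquad\text{for }|x|\ge1,\ j\le3,
\]
and $\psi=\sum_l\psi_l$ for $|x|\ge2C_0R_1$. Let $K$ be the integer part of $\frac\alpha2\log(1/\eps)/\log(C_0R_1)$ and $\psi^K:=\sum_{l<K}\psi_l$. Fix $R_2\ge4C_0R_1$ so large that $(2C_0R_1/R_2)^K\le\eps^6$ for all small $\eps$.

Let $\chi_0$ be smooth, vanishing in $B_1$ and equal to $1$ outside $B_{3/2}$. Let $\chi_1\in C_c^\infty(B_{R_2})$ be equal to $1$ in $B_{R_2/2}$. Put $\phi_2:=\chi_1(\chi_0\psi^K-\psi)$. Then $\dv(m+\nabla\phi_2)=b_0+b_1$, where $b_0:=\Delta(\chi_0\psi^K)\in C_c^\infty(B_2)$ and $b_1\in C_c^\infty(B_{R_2})$ is supported in $\{|x|\ge R_2/2\}$. We have
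\[
\|\phi_2\|_{W^{1,p}}+\|b_0\|_{W^{1,p}}\le C\eps^{-\alpha/2}\|m\|_{L^p},\qquad\|b_1\|_{W^{1,p}}\le C\eps^6\|m\|_{L^p}.
\]
Since $\nabla\psi^K=O(|x|^{-n})$, the integral of $b_0$ is zero, and hence so is that of $b_1$. Bogovskii's operators in $B_2$ and $B_{R_2}$ give $k_2$ and $r_2$ with $\dv k_2=-b_0$ and $\dv r_2=-b_1$, and with the stated bounds.
\end{proof}

\subsection{The basic step}

For open sets $\mc A,\mc B\subset\mc Q$, we write $\mc A\rightsquigarrow\mc B$ if the following holds: for each compact $\mc K_0\subset\mc A$, the conclusion of Proposition~\ref{reloc} is true with $h$ supported in a compact subset of $\mc B$ that does not depend on $M$ and $\eta$, instead of in $\omega\times(0,T)$.

\begin{lemma}\label{step}
There is a ball $V$ centered at $x^\circ$, depending only on $n$ and $p$, such that $V\times I\rightsquigarrow\mc D\times I$ for every open interval $I$ with $\ol{B_{R_2}}\times I\subset\mc Q$.
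\end{lemma}

\begin{proof}
Let $\|v\|_{\bb W}+\|g\|_p\le M$, with $g$ supported in $V'\times I'$, where $V'\subset V$ is a fixed compact set and $I'\subset I$ is a fixed compact interval. Constants may depend on $M$, $T$, $V'$ and $I'$. The number $\sigma_0$, which determines $V$, is chosen in Step~2.

{\sc 1. Concentration of the force.} Divide $I'$ into $\lceil\eps^{-1/2}\rceil$ equal intervals $J_l$. At the start of each, place a time translate of the motion of Lemma~\ref{stir}. We keep the notation $U,\Phi,W,\phi_1,k_1,r_1$ for the resulting objects. Outside a set of times $\Sigma$ with $|\Sigma|\le C\eps^{1/2}$, we have $\Phi=\id$ and $U=W=0$.

Let $G$ be the mollification of $g$ in space at scale $\eps^{1/8}$. It is supported in $V\times I'$ for small $\eps$. Let $\beta_l$ be $3/\eps$ times the indicator function of the middle third of the $l$-th motion. Set
\[
H(t):=\sum_l\beta_l(t)\int_{J_l}G\,ds,\qquad y_0(t):=\int_0^t(H-G)\,ds .
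\]
The function $y_0$ vanishes at the ends of each $J_l$. By H\"older's inequality,
\begin{equation}\label{y0}
\sup_t\|y_0(t)\|_{W^{2,p}}\le C\eps^{\frac12(1-\frac1p)}\eps^{-\frac14}\le C\eps^{1/8}.
\end{equation}

For a field $m$, let $\Phi^\sharp m:=(\nabla\Phi)^Tm\circ\Phi$, and let $\Phi_\sharp$ be the inverse operator. With $L_Wm:=(W\cdot\nabla)m+(\nabla W)^Tm$, we have $\partial_t(\Phi^\sharp m)=\Phi^\sharp(m_t+L_Wm)$. By (c), the force $h_0:=\Phi_\sharp H$ is supported in $\mc D'\times I'$. Also $\|h_0\|_p\le C/\eps$.

{\sc 2. A linear equation without pressure.} We solve
\begin{equation}\label{m}
m_t-\Delta m+L_W(v+m)=-g+h_0\ \text{ in }\R^n\times(0,T),\qquad m(\cdot,0)=0 .
\end{equation}
Write $\Phi^\sharp(v+m)=v+y_0+y$ and $\widetilde\Delta:=\Phi^\sharp\Delta\Phi_\sharp$. Then \eqref{m} is equivalent to
\begin{equation}\label{y}
y_t-\widetilde\Delta y=\widetilde\Delta y_0+G+\Phi^\sharp(v_t-\Delta v-g)-(v_t-\widetilde\Delta v),\qquad y(\cdot,0)=0 .
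\end{equation}
The large quantities $W$ and $H$ do not appear in \eqref{y}, and its right-hand side is bounded in $L^p$. By (b), the coefficients of $\widetilde\Delta$ are bounded, and those of second order differ from those of $\Delta$ by $O(\sigma_0)$. The heat operator satisfies $\|y_t\|_p+\|\nabla^2y\|_p\le C(n,p)\|y_t-\Delta y\|_p$ when $y(\cdot,0)=0$. We fix $\sigma_0=\sigma_0(n,p)$ so that the second-order perturbation is absorbed in this inequality. Lower-order terms are absorbed on short successive intervals. Thus \eqref{y} has a unique solution, and $\|y\|_{\bb W}\le C$.

For $t\notin\Sigma$ we have $\Phi=\id$. Hence
\[
y_t-\Delta y=\Delta y_0+(G-g)+1_\Sigma F,\qquad\|F\|_p\le C .
\]
Use Duhamel's formula, \eqref{y0} and the bound $\|e^{s\Delta}(G-g)(t)\|_{L^p}\le C\eps^{1/8}s^{-1/2}\|g(t)\|_{L^p}$. This gives
\[
\sup_t\|y(t)\|_{L^p}\le C\eps^{1/8}+C|\Sigma|^{1-1/p}\le C\eps^{1/8}.
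\]
By interpolation, $\|y\|_{L^p(0,T;W^{1,p})}\le C\eps^{1/16}$. Now $m=\Phi_\sharp(v+y_0+y)-v$ is bounded in $L^p(0,T;W^{2,p})$ and in $L^\infty(0,T;W^{1,p}\cap W^{1,\infty})$, and it equals $y_0+y$ for $t\notin\Sigma$. Since $|\Sigma|^{1/p}\le C\eps^{2\alpha}$ and $2\alpha\le1/16$, we conclude that
\begin{equation}\label{mest}
\|m\|_{L^p(0,T;W^{1,p})}\le C\eps^{2\alpha},\qquad\|m\|_{L^\infty(0,T;W^{1,p}\cap W^{1,\infty})}\le C,\qquad\|m_t\|_p\le C\eps^{-4}.
\end{equation}
The last bound comes from \eqref{m} and (d).

{\sc 3. The correction.} Fix $\chi\in C_c^\infty(B_{R_1}\times I)$ equal to $1$ near $\ol{B_{R_1/2}}\times I'$. The field $m_1:=\chi m$ satisfies \eqref{mest}. It also satisfies \eqref{m}, with the extra term $e_0:=(\chi_t-\Delta\chi)m-2(\nabla\chi\cdot\nabla)m$ on the right. Applying Lemma~\ref{cloak} at each time, we define the divergence-free field
\[
z:=U+\Pi m_1=m_1+\nabla\phi+k+r,
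\]
where $\phi:=\phi_1+\phi_2$, $k:=k_1+k_2$ and $r:=r_1+r_2$.

Put $\rd a:=\nabla a-\nabla a^T$, which vanishes on gradients. We have the identities
\[
(a\cdot\nabla)a=(\rd a)a+\tfrac12\nabla|a|^2,\qquad L_Wa=(\rd a)W+\nabla(W\cdot a).
\]
They give
\[
\begin{aligned}
\mc N(v+z)-\mc N(v)={}&(\partial_t-\Delta)z+(\rd m_1)v+\rd(v+m_1)\,z\\
&+(\rd k+\rd r)(v+z)+\nabla\big(v\cdot z+\tfrac12|z|^2\big).
\end{aligned}
\]
Substituting the equation for $m_1$, we obtain the identity in \eqref{rel} with
\[
\begin{aligned}
\varpi&:=W\cdot(v+m_1)-(\partial_t-\Delta)\phi-v\cdot z-\tfrac12|z|^2,\\
h&:=h_0+(\partial_t-\Delta)k+(\rd k)(v+z),\\
e&:=e_0+(\rd m_1)v+\rd(v+m_1)(z-W)+(\partial_t-\Delta)r+(\rd r)(v+z).
\end{aligned}
\]
All these functions are supported in a fixed compact subset of $\ol{B_{R_2}}\times I$, and $h$ vanishes for $x\notin\mc D'\cup\ol{B_2}$.

Let us estimate $e$ in $L^p$. By \eqref{mest}, its first two terms are $O(\eps^{2\alpha})$. In the third term, $\rd(v+m_1)$ is uniformly bounded and, by (d) and Lemma~\ref{cloak},
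\[
\|z-W\|_p\le\|U-W\|_p+\|\Pi m_1\|_p\le C|\Sigma|^{1/p}+C\eps^{-\alpha}\eps^{2\alpha}\le C\eps^\alpha .
\]
By (e), Lemma~\ref{cloak} and \eqref{mest}, we have $\|(\partial_t-\Delta)r\|_p\le C\eps$, $\|\rd r\|_\infty\le C\eps^5$ and $\|v+z\|_p\le C\eps^{-4}$. Therefore $\|e\|_p\le C\eps^\alpha$, and we fix $\eps$ so that this is at most $\eta$.

For this $\eps$, the fields $m_1,z,k,r,\nabla\phi\in\bb W$ and $h_0\in L^p$ are continuous affine functions of $(v,g)$, and so is $(\partial_t-\Delta)\phi\in L^p(0,T;W^{1,p})$. The nonlinear terms are compactly supported products of elements of $\bb W$ and their gradients. Weak convergence in $\bb W$ implies locally uniform convergence of both. Hence $(v,g)\mapsto(z,\varpi,h,e)$ is weakly continuous and has bounded range.
\end{proof}

\subsection{Conclusion}

The relation $\rightsquigarrow$ has three elementary properties.
\begin{itemize}
\item If $\mc A\subset\mc B$, then $\mc A\rightsquigarrow\mc B$. Take $h=g$ and $z=\varpi=e=0$.
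\item It is transitive. Apply the first map with $\eta/2$. The resulting pairs $(v+z,h)$ form a bounded set, and $h$ is supported in a fixed compact set. Apply the second map to these pairs with $\eta/2$, and add the two identities \eqref{rel}.
\item If $\mc A_i\rightsquigarrow\mc B$ for all $i$, then $\bigcup_i\mc A_i\rightsquigarrow\mc B$. Split $g$ by a finite partition of unity on $\mc K_0$, and treat the pieces one after another in the same way.
\end{itemize}

The operator $\mc N$ is covariant under rigid changes of the space variable and under parabolic scaling, and $V$ and $R_2$ do not depend on $T$. The images of $V$ under the rotations about the center of $\mc D$, together with $\mc D$, cover a larger concentric ball. So Lemma~\ref{step} gives $\kappa>1$ and $R>\kappa$, depending only on $n$ and $p$, such that
\begin{equation}\label{grow}
B(x,\kappa r)\times I\rightsquigarrow B(x,r)\times I\qquad\text{whenever }\ \ol{B(x,Rr)}\times I\subset\mc Q .
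\end{equation}

Let $\mc B:=\mc Q\cap(\omega\times(0,T))$, and let $\mc A$ be the union of all the open sets $\mc A'$ with $\mc A'\rightsquigarrow\mc B$. Then $\mc A\rightsquigarrow\mc B$, and we must show that $\mc A=\mc Q$.

Otherwise, for some $t$ the section $\mc A_t$ is a nonempty proper open subset of the connected set $\mc Q_t$. So it has a boundary point in $\mc Q_t$. Take $x\in\mc A_t$ so close to this point that $d:=\dist(x,\R^n\setminus\mc A_t)$ satisfies $\ol{B(x,Rd)}\subset\mc Q_t$. Choose $r\in(d/\kappa,d)$. For a small open interval $I\ni t$, we have $B(x,r)\times I\subset\mc A$ and $\ol{B(x,Rr)}\times I\subset\mc Q$. By \eqref{grow} and transitivity, $B(x,\kappa r)\subset\mc A_t$. This contradicts $\kappa r>d$. \hfill$\Box$

\end{appendices}

\end{document}
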